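# Strictly ergodic aperiodic subshifts with uniform frequencies on every countable group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every countably infinite group has a strongly aperiodic, minimal and uniquely ergodic subshift on $\{0,1\}$ with any prescribed density $\alpha\in(0,1)$ of 1's. Given any finite sets $T_1,T_2,\dots$, the subshift can be chosen so that each pattern has its limiting frequency on every translate of $T_n$, up to an error $O(\sqrt{\log(2n|T_n|)/|T_n|})$. For general sequences this order is optimal. Taking balls, we obtain subshifts of uniform density on every infinite finitely generated group, which answers a question of Aubrun, Barbieri and Thomassé. We also show that an ergodic action of a free group need not have a uniquely ergodic model, which answers a question of Seward.

## Introduction

Sturmian subshifts combine several kinds of regularity. They have no periodic point, they are minimal, and the frequency of a pattern can be read on any long interval. In this article we realize this combination on every countably infinite group, with intervals replaced by a prescribed sequence of finite sets.

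Gao, Jackson and Seward [8] proved that every countable group has a strongly aperiodic subshift on $\{0,1\}$. Aubrun, Barbieri and Thomassé [1] reproved this with the Lovász local lemma and gave a $G$-effectively closed example on a large alphabet. On infinite finitely generated amenable groups they also built subshifts in which the density of 1's tends to $\alpha$ along Følner sequences. These need not be strongly aperiodic. They asked whether every infinite finitely generated group has a subshift of *uniform density* $\alpha$, meaning that the density converges along all balls of growing radius.

Later work produced strongly aperiodic subshifts with an invariant measure (Seward and Tucker-Drob [15]) and with almost full dimension or entropy (Bernshteyn [2]). Elek [7] obtained free minimal Cantor actions with an invariant measure. For amenable groups, the Jewett–Krieger theorem provides strictly ergodic models [16]. The result closest to ours is due to Bernshteyn [3]. It keeps the statistics on all translates of the sets $T_n$ inside one fixed neighborhood of a Bernoulli measure, provided that $|T_n|\ge C\log(n+2)$. There the error does not tend to zero. Our main result makes it do so, for all patterns at once.

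**Theorem 2.1.** *Let $G$ be a countably infinite group, $(T_n)_{n\ge1}$ a sequence of non-empty finite subsets of $G$, $\alpha\in(0,1)$ and $\varepsilon>0$. There is a non-empty subshift $X\subset\{0,1\}^G$ with the following properties.*

1. *$X$ is strongly aperiodic and minimal, and has a unique invariant probability measure $\mu$. This measure is a factor of a Bernoulli shift and gives the symbol 1 probability $\alpha$.*
2. *For every pattern $p$ there is $C_p$ such that, for all $x\in X$, $g\in G$ and $n\ge1$,*
$$\big|\operatorname{dens}(p,gT_n,x)-\mu([p])\big|\le C_p\sqrt{\frac{\log(2n|T_n|)}{|T_n|}}.$$
3. *On each finite support $F$, at least $e^{(H(\alpha)-\varepsilon)|F|}$ patterns appear in $X$, where $H(\alpha)=-\alpha\log\alpha-(1-\alpha)\log(1-\alpha)$.*

To our knowledge, even the existence of a free strictly ergodic action of every countable group is new. The theorem answers the question of [1] (Corollary 2.8). It also yields a binary subshift which is at once strongly aperiodic, $G$-effectively closed and of uniform density (Corollary 2.9).

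By item 2, frequencies converge uniformly whenever $|T_n|/\log n\to\infty$. In Section 3 we show that, in every group, neither this condition nor the error term can be improved for general sequences. We also show that the Jewett–Krieger theorem fails outside the amenable setting, answering a question of Seward [5, Question 5.4].

**Theorem 3.3.** *Every non-abelian countable free group has an essentially free ergodic probability measure preserving action with no uniquely ergodic topological model.*

As observed in [1], a direct use of the local lemma does not give errors tending to zero. Enforcing the constraints of one scale slightly shifts the frequencies seen at larger scales. We therefore repair a random configuration in stages, and center each new constraint at the frequency produced by the repairs already defined.

The repairs use the resampling idea of Moser and Tardos [14], and our control of their output is modeled on Haeupler, Saha and Srinivasan [10]. Weighted families of forbidden events appear in [2], and the repeated reduction of one local problem to another appears in [4]. The recent proof of the Komlós conjecture [9] offers another way to balance the single symbol 1 when $\sum 1/|T_n|<\infty$. We do not use it.

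## 1. Preliminaries

Throughout, $G$ is countably infinite and logarithms are natural. The group acts on $\Lambda^G$ by $(gx)_h=x_{g^{-1}h}$. A *pattern* is an element $p\in\{0,1\}^F$ with $F$ finite, and $[p]=\{x: x|_F=p\}$. For a function $f$ and a non-empty finite set $T$ we write
$$\Sigma_Tf(x)=\sum_{t\in T}f(t^{-1}x),\qquad \operatorname{dens}(p,T,x)=\frac{\Sigma_T\mathbf 1_{[p]}(x)}{|T|}.$$
The pattern with a single 1 at $1_G$ is denoted by 1.

A subshift is *strongly aperiodic* if all its stabilizers are trivial. It is *strictly ergodic* if it is minimal and has exactly one invariant probability measure. For finitely generated $G$, it is *$G$-effectively closed* if a defining set of forbidden patterns can be enumerated with the word problem of $G$ as an oracle.

Fix an enumeration $g_1=1_G,g_2,\dots$ of $G$ and let $F_i=\{g_1,\dots,g_i\}$. In proving Theorem 2.1 we move the given sets to the odd indices and assume that $T_{2i}=F_i$. This only affects the constants. Put $h_n=2n|T_n|$.

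**Lemma 1.1.** *There is a left-invariant metric $d$ on $G$ whose closed balls $K_r$ around $1_G$ satisfy $|K_r|\le2e^r$ and $T_n\subset K_{3\log h_n}$.*

*Proof.* For each $n$ and each $t\in T_n$, introduce letters for $t$ and $t^{-1}$ of cost $3\log h_n$. Let $d(g,h)$ be the least total cost of a word representing $g^{-1}h$. The sum of $e^{-\text{cost}}$ over all letters is at most $\sum_n 1/(4n^3)<1/2$, so the sum over all words is at most 2. Hence at most $2e^r$ words have cost at most $r$. ∎

Let $\Lambda$ be a cube $[0,1)^m$. We write $\lambda$ for product Lebesgue measure on $\Lambda^G$, whatever $m$ is. A *local event* is a Borel set $A\subset\Lambda^G$ together with a finite *support* $S_A$ of coordinates that determine it. We put
$$|A|=|S_A|,\qquad \rho(A)=\sum_{s,s'\in S_A}e^{Md(s,s')},\qquad M=2000.$$

**Definition 1.2.** A *system* $\mathcal A$ is a finite or infinite list of local events whose supports contain $1_G$. For $\theta>0$ let
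$$\|\mathcal A\|_\theta=\sum_{A\in\mathcal A}\lambda(A)e^{\theta|A|},\qquad W_\theta(\mathcal A)=\sum_{A\in\mathcal A}\lambda(A)e^{\theta|A|}\rho(A).$$
A finite measure $\nu$ is *$(a,\theta)$-dominated* if $\nu(A)\le a\lambda(A)e^{\theta|A|}$ for every local event $A$. Empty supports are allowed here, so such a measure has mass at most $a$.

## 2. Strictly ergodic strongly aperiodic subshifts

We first describe one repair, which almost squares the weight of a system. We then iterate it, choose the events to be forbidden, and pass to the limit.

### 2.1. One round of resampling

Let $D\ge2$, $\theta=e^{-200D}$ and $\theta'=\theta^{3/2}$. Fix a system $\mathcal A$ on $\Lambda^G$ such that
$$\|\mathcal A\|_\theta\le\theta^6,\qquad W_\theta(\mathcal A)\le 1/4.\tag{1}$$
A member of $\mathcal A$ is *short* if its support has diameter at most $D$, and *long* otherwise. A *block* is a pair $(g,A)$ with $A$ short. We view it as the event $gA$ with support $gS_A$, and call $g$ its *base*. Note that a block contains its base in its support.

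Write a point of $(\Lambda\times\Lambda\times[0,1))^G$ as $\omega=(\omega',\omega'',\xi)$. A block is *violated* if it contains $\omega'$. The *cluster* $C(v)$ of $v\in G$ consists of $v$ and all sites joined to $v$ by a succession of overlapping supports of violated blocks.

Suppose that all clusters are finite and that $\xi$ is injective. In each cluster, order the violated blocks $(g,A)$ by the position of $A$ in $\mathcal A$ and then by $\xi_g$. Go through them in this order, and *select* a block if its support misses those of the blocks already selected. The selected blocks form a maximal family of violated blocks with disjoint supports. Let $\Psi(\omega)\in\Lambda^G$ equal $\omega''$ on their supports and $\omega'$ elsewhere.

The map $\Psi$ is Borel and equivariant on its invariant domain. One computes $\Psi(\omega)_v$ by exploring the cluster of $v$, which only reads the coordinates in
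$$N(v,\omega)=C(v)K_D.$$

For a local event $A$, put $w(A)=\lambda(A)e^{\theta'|A|}$ and $\bar w(A)=w(A)e^{\theta^5|A|}$. Since $\theta'+\theta^5\le\theta/2$ and $y\le e^{y/2}$ for all real $y$,
$$|A|\bar w(A)\le\theta^{-1}\lambda(A)e^{\theta|A|}.$$
We write $B\ni v$ when the support of the block $B$ contains $v$. Counting translates gives
$$\sum_{B\ni v}w(B)\le\sum_{A\in\mathcal A}|A|\bar w(A)\le\theta^5.\tag{2}$$

Let $A$ be any local event and $I$ a finite family of blocks with disjoint supports. Define $A[I]$ as the set of $\omega$ such that:

- all blocks of $I$ are violated;
- the configuration equal to $\omega''$ on their supports and to $\omega'$ elsewhere lies in $A$.

Its support is $S_A\cup\bigcup_{B\in I}S_B$. The defining conditions involve disjoint sets of independent variables, so $\lambda(A[I])=\lambda(A)\prod_{B\in I}\lambda(B)$. Let $\mathcal I(A)$ be the set of such families, the empty one included, all of whose blocks meet $S_A$. Using (2), we get
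$$w(A[I])\le w(A)\prod_{B\in I}w(B),\qquad \sum_{I\in\mathcal I(A)}\prod_{B\in I}w(B)\le e^{\theta^5|A|}.\tag{3}$$

**Lemma 2.2.** *There is a system $\mathcal A'$ such that*
$$\Psi^{-1}\Big(\bigcup\mathcal A\Big)\subset\bigcup\mathcal A',\qquad\|\mathcal A'\|_{\theta'}\le2\theta^{10},\qquad W_{\theta'}(\mathcal A')\le W_\theta(\mathcal A).$$

*Proof.* Let $\mathcal A'$ list the events $A[I]$ with $A\in\mathcal A$ and $I\in\mathcal I(A)$, omitting $I=\emptyset$ when $A$ is short. If $\Psi(\omega)\in A$, then $\omega\in A[I]$, where $I$ consists of the selected blocks meeting $S_A$. If $A$ is short and $I$ were empty, then $(1_G,A)$ would be violated and disjoint from all selected blocks, against maximality. This proves the inclusion.

By (2) and (3), the terms of $\|\mathcal A'\|_{\theta'}$ with $I\ne\emptyset$ sum to at most
$$\sum_Aw(A)\big(e^{\theta^5|A|}-1\big)\le\theta^5\sum_A|A|\bar w(A)\le\theta^{10}.$$
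The other terms come from long events and sum to at most $e^{-MD}W_\theta(\mathcal A)\le\theta^{10}$.

Now write $W=W_\theta(\mathcal A)$, and let $V$ be the contribution of the short events to $W$. For every site $v$,
$$\sum_{B\ni v}w(B)\sum_{s\in S_B}e^{Md(v,s)}\le V,\qquad\sum_{B\ni v}w(B)\rho(B)\le V/\theta.\tag{4}$$
We split the ordered pairs of sites in $\rho(A[I])$ into four kinds and bound their contributions to $W_{\theta'}(\mathcal A')$. Once one or two blocks of $I$ are fixed, summing over the other blocks replaces $w(A)$ by at most $\bar w(A)$.

- *Both sites lie in $S_A$.* Long events contribute at most $W-V$. Short events have $I\neq\emptyset$ and contribute at most $\theta^5\sum_{A\text{ short}}|A|\bar w(A)\rho(A)\le\theta^4V$.
- *One lies in $S_A$ and one in a block $B$.* Apply the triangle inequality through a site of $S_A\cap S_B$, then (4). This gives at most $2WV$.
- *They lie in different blocks.* Pass through a site of $S_A$ in each of the two blocks. This gives at most $WV^2$.
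- *They lie in the same block.* By (2) and (4), this gives at most $\sum_A|A|\bar w(A)V/\theta\le\theta^4V$.

The total is at most $W-V+V(2\theta^4+2W+W^2)\le W$. ∎

**Lemma 2.3.** *Let $\nu$ be an $(a,\theta')$-dominated measure on $(\Lambda\times\Lambda\times[0,1))^G$. Then $\Psi$ is defined $\nu$-almost everywhere. For $v,v'\in G$, the image under $\Psi$ of the restriction of $\nu$ to $\{\omega:v'\in N(v,\omega)\}$ is $(a\theta^s,\theta)$-dominated, where $s=\lfloor d(v,v')/(5D)\rfloor$. In particular, $\Psi_*\nu$ is $(a,\theta)$-dominated.*

*Proof.* Call *$s$-chain* a sequence $J$ of $s$ blocks with disjoint supports whose bases $b_1,\dots,b_s$ satisfy $d(b_{j-1},b_j)\le5D$, where $b_0=v$. By Lemma 1.1 and (2),
$$\sum_J\prod_{B\in J}w(B)\le(2e^{5D}\theta^5)^s\le\theta^s.$$

We claim that if $v'\in C(v)K_D$, then every maximal disjoint family of violated blocks contains an $s$-chain. We may assume $s\ge1$. There is a path with steps at most $D$ from $v$ to within distance $D$ of $v'$, all of whose sites lie in violated blocks. By maximality, each of these sites is within $2D$ of the base of a block of the family. These bases form a walk with steps at most $5D$. After erasing its loops we are left with $m$ distinct bases, and
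$$d(v,v')\le2D+5D(m-1)+3D=5Dm.$$
Thus $m\ge s$, which proves the claim.

If $C(v)$ is infinite, there are violated $s$-chains for every $s$. This event has measure at most $a\theta^s$ for every $s$, so it is null. The local events $\xi_g=\xi_h$ with $g\ne h$ are null as well. Hence $\Psi$ is defined almost everywhere.

Finally, let $A$ be a local event, and suppose that $\Psi(\omega)\in A$ and $v'\in N(v,\omega)$. Take an $s$-chain $J$ of selected blocks, and let $I$ consist of the other selected blocks meeting $S_A$. Then $\omega\in A[I\cup J]$. By (3), the union of all such events has measure at most $a\bar w(A)\theta^s\le a\theta^s\lambda(A)e^{\theta|A|}$. ∎

### 2.2. Iterating the repair

Put $\gamma=\min(\alpha,1-\alpha)/2$, and let
$$D_k=(3/2)^kD_0,\qquad\theta_k=e^{-200D_k},$$
where $D_0\ge2$ is so large that $\theta_0\le\min(\varepsilon,\gamma^2/4)$. Note that $\theta_{k+1}=\theta_k^{3/2}$.

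Set $\Lambda_0=[0,1)$, $\Lambda_{k+1}=\Lambda_k\times\Lambda_k\times[0,1)$ and $\Omega_k=\Lambda_k^G$. Functions on $\Omega_k$ are regarded as functions on $\Omega_{k+1}$ through the component $\omega'$. They are thus also functions on the inverse limit $\Omega_\infty$, which is a Bernoulli shift.

We shall define inductively systems $\mathcal A_k$ on $\Omega_k$ satisfying (1) with $\theta=\theta_k$. Each gives a repair $\Psi_k:\Omega_{k+1}\to\Omega_k$. Once $\mathcal A_0,\dots,\mathcal A_{k-1}$ are known, let
$$\Phi_k=\Psi_0\circ\dots\circ\Psi_{k-1}:\Omega_k\to\Omega_0,$$
with $\Phi_0$ the identity. By Lemma 2.3, $\Phi_k$ is defined $\lambda$-almost everywhere and its law is $(1,\theta_0)$-dominated.

The value $\Phi_k(\omega)_{1_G}$ is computed by nested explorations: each coordinate requested by $\Psi_j$ is obtained from an exploration for $\Psi_{j+1}$. Let $U_k$ be the event that this procedure meets a tie between labels $\xi$ or requests a site outside $K_{20D_k}$. Let $\phi_k(\omega)$ be its result off $U_k$, and 0 on $U_k$. Both $U_k$ and $\phi_k$ depend only on the coordinates in $K_{20D_k}$. On the domain of $\Phi_k$ we have $\phi_k(\omega)=\Phi_k(\omega)_{1_G}$ whenever $\omega\notin U_k$.

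**Lemma 2.4.** *We have $\lambda(U_k)\le e^{-78D_k}$ and $\lambda(\phi_{k+1}\ne\phi_k)\le3e^{-78D_k}$.*

*Proof.* Put $\omega^k=\omega$ and $\omega^j=\Psi_j(\omega^{j+1})$. For almost every $\omega\in U_k$ there are sites $v_0=1_G,v_1,\dots,v_k$ such that $v_{j+1}\in N(v_j,\omega^{j+1})$ and $v_k\notin K_{20D_k}$. Fix these sites and apply Lemma 2.3 for $j=k-1,\dots,0$. The probability of the $k$ memberships is at most
$$\prod_{j<k}\theta_j^{\lfloor d(v_j,v_{j+1})/(5D_j)\rfloor}.$$
Since $\sum_jd(v_j,v_{j+1})>20D_k$, it follows that
$$\lambda(U_k)\le e^{-180D_k}\prod_{j<k}\sum_{v\in G}e^{9d(1_G,v)}\theta_j^{\lfloor d(1_G,v)/(5D_j)\rfloor}.$$
By Lemma 1.1, the $j$-th factor is at most $\sum_{s\ge0}2e^{50(s+1)D_j}\theta_j^s\le e^{51D_j}$. As $\sum_{j<k}D_j\le2D_k$, the first bound follows.

Now let $\omega$ lie in the domain of $\Phi_{k+1}$. Suppose that $\omega\notin U_{k+1}$, that $\omega'\notin U_k$, and that no violated block of $\mathcal A_k$ meets $K_{20D_k}$. Then $\Psi_k(\omega)$ agrees with $\omega'$ on $K_{20D_k}$, so $\phi_{k+1}(\omega)=\phi_k(\omega')$. By (2), the exceptions have probability at most
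$$e^{-78D_{k+1}}+e^{-78D_k}+2e^{20D_k}\theta_k^5\le3e^{-78D_k}.\qquad∎$$

### 2.3. The forbidden events

The following concentration inequality is proved by Janson's method [11].

**Lemma 2.5.** *Let $\psi$ be a Borel function depending on a non-empty finite set $S$ of coordinates, with $|\psi|\le1$ and $\lambda(\psi\ne0)\le q$, where $q>0$. Put $\chi=|S|^2$. If $|T|=L\geq 1$ and $u>0$, then*
$$\lambda\Big(\Big|\Sigma_T\psi-L\int\psi\Big|>\chi u+2\sqrt{\chi qLu}\Big)\le2e^{-u}.$$

*Proof.* Each set $tS$ meets fewer than $\chi$ other translates of $S$. So $T$ splits into $\chi$ classes, in each of which the summands are independent. For $|y|\le1$, the inequality $e^{y\psi}\le1+y\psi+y^2\psi^2$ gives $\int e^{y(\psi-\int\psi)}\le e^{y^2q}$. By Hölder's inequality over the classes,
$$\int e^{z(\Sigma_T\psi-L\int\psi)}\le e^{\chi z^2qL}\qquad\text{for }|z|\le1/\chi.$$
Apply Markov's inequality with $z=\pm\min\{1/\chi,\sqrt{u/(\chi qL)}\}$. ∎

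An *$(i,L)$-box* is a subset of $\Omega_0$ defined by requiring each coordinate in $F_i$ to lie in some interval $[l/L,l'/L)$, with integers $0\le l<l'\le L$. There are at most $L^{2i}$ of them. For such a box $Q$, let $f_j^Q(\omega)$ be the indicator that $(\phi_j(v^{-1}\omega))_{v\in F_i}$ satisfies the conditions defining $Q$.

We say that $n$ has *level $k$* if
$$e^{100D_k}\le\frac{|T_n|}{\log h_n}<e^{150D_k}.\tag{5}$$
Every $n$ with $|T_n|\ge e^{100D_0}\log h_n$ has exactly one level. Below, $C_1,C_2,C_3$ are absolute constants.

**Lemma 2.6.** *Suppose that $\Phi_k$ has been defined. There is a system $\mathcal Z_k$ on $\Omega_k$ with $W_{\theta_k}(\mathcal Z_k)\le\theta_k^6/2$ and the following property. If $\omega\notin\bigcup\mathcal Z_k$ lies in the domain of $\Phi_k$, $n$ has level $k$, $L=|T_n|$ and $Q$ is an $(i,L)$-box, then*
$$\Big|\Sigma_{T_n}\mathbf 1_Q(\Phi_k\omega)-L\int f_k^Q\Big|\le C_2\,i^3\sqrt{L\log h_n}.\tag{6}$$

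*Proof.* Fix $i$ and $n$, and put $h=h_n$ and $u=10^5i\log h$. For an $(i,L)$-box $Q$, let $\psi_0=f_0^Q$ and $\psi_j=f^Q_j-f^Q_{j-1}$ for $1\le j\le k$. Let $\psi_{k+1}$ be the indicator that $v^{-1}\omega\in U_k$ for some $v\in F_i$. On the domain of $\Phi_k$,
$$\Big|\mathbf 1_Q\circ\Phi_k-\sum_{j\le k}\psi_j\Big|\le\psi_{k+1}.\tag{7}$$
By Lemmas 1.1 and 2.4, Lemma 2.5 applies with these parameters:

- for $\psi_0$: $\chi=i^2$ and $q=1$;
- for $\psi_j$ with $1\le j\le k$: $\chi\le4i^2e^{40D_j}$ and $q=3ie^{-52D_j}$;
- for $\psi_{k+1}$: $\chi\le4i^2e^{40D_k}$ and $q=ie^{-78D_k}$.

Let $Z_{i,n}$ be the event that, for some $Q$ and some $j\le k+1$, the sum $\Sigma_{T_n}\psi_j$ has the deviation described in Lemma 2.5, with $(j+1)u$ in place of $u$. Then $\lambda(Z_{i,n})\le4h^{2i}e^{-u}$.

Off $Z_{i,n}$, the $k+2$ deviations add up to at most
$$C_1\big(i^2e^{41D_k}u+i^{3/2}\sqrt{Lu}\big),$$
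because the series $\sum_j\sqrt{j+1}\,e^{-6D_j}$ is bounded by an absolute constant. By (5),
$$e^{41D_k}\le\sqrt{L/\log h}\qquad\text{and}\qquad L\int\psi_{k+1}\le iLe^{-78D_k}\le i\sqrt{L\log h}.$$
Together with (7), this gives (6).

It remains to bound the weight. Give $Z_{i,n}$ the support $S=\{1_G\}\cup T_nF_iK_{20D_k}$. By (5),
$$\theta_k|S|\le3iLe^{-180D_k}\le i\log h.$$
Also $e^{100D_k}\le2L\le h$, so $20D_k\le\log h$ and $\theta_k^6\ge h^{-12}$. Since $F_i=T_{2i}$ and $3\log(4i^2)\le6i\log h$, we have $S\subset K_{10i\log h}$. Hence $\rho(Z_{i,n})\le4h^{20(M+1)i}$, and
$$\lambda(Z_{i,n})e^{\theta_k|S|}\rho(Z_{i,n})\le16h^{(40023-10^5)i}\le\theta_k^6h^{-10i}.$$
As $\sum_{i,n}(2n)^{-10i}<1/2$, we may let $\mathcal Z_k$ list all $Z_{i,n}$ with $i\ge1$ and $n$ of level $k$. ∎

For aperiodicity we adapt the events used in [1]. Let $m_0$ be a large integer. For $i\ge2$, scan $g_1,g_2,\dots$ and greedily choose a set $P_i$ of $m=m_0i$ elements with $P_i\cap g_iP_i=\emptyset$. Each choice rules out at most two further elements, so $1_G\in P_i\subset F_{3m}$. Let $R_i\subset\Omega_0$ be the event that no $t\in P_i$ satisfies both $y_t<\gamma$ and $y_{g_it}\ge1-\gamma$.

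**Lemma 2.7.** *If $m_0$ is large enough, the system $\mathcal R=(R_i)_{i\ge2}$ satisfies $W_{\theta_0}(\mathcal R)\le\theta_0^6/2$.*

*Proof.* We have $\lambda(R_i)=(1-\gamma^2)^m$ and $|R_i|=2m$. The support lies in $F_{3m}F_{3m}\subset K_{6\log(36m^2)}$. As $\theta_0\le\gamma^2/4$, the contribution of $R_i$ is at most $4m^2(36m^2)^{12M}e^{-\gamma^2m/2}$. The sum over $i$ tends to 0 as $m_0\to\infty$. ∎

### 2.4. The subshift

*Proof of Theorem 2.1.* Define
$$\mathcal A_0=\mathcal R\cup\mathcal Z_0,\qquad\mathcal A_{k+1}=\mathcal A_k'\cup\mathcal Z_{k+1},$$
where $\mathcal A_k'$ comes from Lemma 2.2. This is not circular, since $\mathcal Z_{k+1}$ depends only on $\Psi_0,\dots,\Psi_k$. Condition (1) holds for $\mathcal A_0$ because $\|\cdot\|_\theta\le W_\theta$. It persists because
$$\|\mathcal A_{k+1}\|_{\theta_{k+1}}\le2\theta_k^{10}+\tfrac12\theta_{k+1}^6\le\theta_{k+1}^6,\qquad W_{\theta_{k+1}}(\mathcal A_{k+1})\le\sum_{j\le k+1}\theta_j^6\le\tfrac14.$$

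*The limit.* By Lemma 2.4 and the Borel–Cantelli lemma, for almost every $\omega\in\Omega_\infty$ and every $g$, the values $\phi_k(g^{-1}\omega)$ and $\Phi_k(\omega)_g$ are eventually constant and equal. Call this value $y_g$, and let $\nu$ be the law of $y\in\Omega_0$. It is an invariant measure and a factor of a Bernoulli shift. For every local event $A$ we have $\nu(A)=\lim_k\lambda(\Phi_k^{-1}A)$, so $\nu$ is $(1,\theta_0)$-dominated.

Suppose that a local event $A$ satisfies $\Phi_k^{-1}A\subset\bigcup\mathcal A_k$ for some $k$. By Lemma 2.2 the same holds for all larger $k$. Since $\lambda(\bigcup\mathcal A_k)\le\theta_k^6\to0$, we get $\nu(A)=0$. Thus $\nu$-almost every $y$ avoids all the $R_i$ and satisfies (6) with $y$ in place of $\Phi_k\omega$.

Lemma 2.4 also gives $|\nu(Q)-\int f_k^Q|\le4ie^{-78D_k}$. Using (5), we conclude that almost surely
$$\big|\Sigma_{T_n}\mathbf 1_Q(y)-L\nu(Q)\big|\le C_3\,i^3\sqrt{L\log h_n}\tag{8}$$
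for every $n$ that has a level and every $(i,L)$-box $Q$, where $L=|T_n|$.

*Passing to two symbols.* By domination, the law of $y_{1_G}$ has density at most 2. Hence there is $\beta$ with $\nu(y_{1_G}<\beta)=\alpha$, and $\gamma\le\beta\le1-\gamma$. Put $x_g=1$ if $y_g<\beta$, and $x_g=0$ otherwise. Let $\mu$ be the law of $x$, and let $X$ be the support of $\mu$. Any condition on finitely many coordinates of $x$ that holds almost surely holds on all of $X$.

*Frequencies.* Let $p$ have support in $F_i$. The set of $y$ for which $x\in[p]$ lies between two $(i,L)$-boxes $Q^-\subset Q^+$, where $Q^-$ may be empty. On $Q^+\setminus Q^-$, some coordinate in $F_i$ lies in the grid interval containing $\beta$, so $\nu(Q^+\setminus Q^-)\le2i/L$. Applying (8) to both boxes proves item 2 for $g=1_G$ when $n$ has a level. For the other $n$, item 2 is trivial once $C_p\ge e^{50D_0}$. The invariance of $X$ gives it for all $g$.

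*Strict ergodicity.* Along $T_{2n}=F_n$, the frequency of each pattern $p$ converges to $\mu([p])$ uniformly on $X$. Integrating against any invariant probability measure on $X$ shows that this measure is $\mu$. A pattern that appears in $X$ has positive measure, so it appears in every $x\in X$. Hence $X$ is minimal.

*Aperiodicity.* Since $\nu(R_i)=0$, every $x\in X$ has some $t\in P_i$ with $x_t=1$ and $x_{g_it}=0$. So $g_i^{-1}x\ne x$ for all $i\ge2$.

*Counting patterns.* If $p\in\{0,1\}^F$ contains $l$ ones, domination gives $\mu([p])\le e^{\theta_0|F|}\beta^l(1-\beta)^{|F|-l}$. The Shannon entropy of $x|_F$ is therefore at least
$$|F|\big(-\alpha\log\beta-(1-\alpha)\log(1-\beta)-\theta_0\big)\ge|F|(H(\alpha)-\varepsilon).$$
This entropy is at most the logarithm of the number of patterns, which proves item 3. ∎

### 2.5. Uniform density and computational properties

In this subsection $G$ is finitely generated, and $B_r$ is the ball of radius $r\ge1$ in a word metric.

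**Corollary 2.8.** *For every $\alpha\in(0,1)$ there is a strongly aperiodic, strictly ergodic subshift $X\subset\{0,1\}^G$ such that, for every finite generating set,*
$$\sup_{x\in X,\,g\in G}\big|\operatorname{dens}(1,gB_r,x)-\alpha\big|=O\Big(\sqrt{\log|B_r|/|B_r|}\Big).$$

*Proof.* Enumerate the finite generating sets, and place the ball of radius $r$ for the $j$-th one at index $n=2^{j-1}(2r-1)$. Then $n\le2^j|B_r|$, and Theorem 2.1 applies. ∎

Constant configurations cover $\alpha\in\{0,1\}$, so the question of [1] has a positive answer. The radius needed for an error of $1/n$ is $O(n^2\log n)$ in every group, and $O(\log n)$ under exponential growth. The bound in [1] is $O(n5^n)$ for groups of polynomial growth. When $G$ is amenable, unique ergodicity also gives convergence along every Følner sequence.

**Corollary 2.9.** *Fix a finite generating set and a computable $\alpha\in(0,1)$. There is a non-empty, strongly aperiodic, $G$-effectively closed subshift $Y\subset\{0,1\}^G$ that satisfies the estimate of Corollary 2.8 and carries an invariant probability measure.*

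*Proof.* Run the construction with $G$ enumerated in shortlex order. Define $Y$ by forbidding:

- the patterns $p$ on $P_i\cup g_iP_i$ having no $t\in P_i$ with $p_t=1$ and $p_{g_it}=0$;
- the patterns on $B_r$ whose density differs from $\alpha$ by more than $C\sqrt{\log|B_r|/|B_r|}$.

For a large enough integer $C$ we have $X\subset Y$. Given the integers $m_0$ and $C$, both families can be enumerated from the word problem. The first family forces strong aperiodicity, and the second forces the estimate. ∎

## 3. Limits to the realization of frequencies

We first show that item 2 of Theorem 2.1 is sharp, even for the symbol 1 in a single configuration. The argument is the standard discrepancy bound for random set systems.

**Proposition 3.1.** *Let $G$ be countably infinite and $\alpha\in(0,1)$.*

1. *There are $c>0$ and sets $T_n$ with $|T_n|/\log n\to\infty$ such that every $x\in\{0,1\}^G$ satisfies, for infinitely many $n$,*
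$$|\operatorname{dens}(1,T_n,x)-\alpha|\ge c\sqrt{\log(2n|T_n|)/|T_n|}.$$
2. *For every $K$ there are sets $T_n$ with $|T_n|\ge K\log n$ such that no $x$ satisfies $\operatorname{dens}(1,T_n,x)\to\alpha$.*

*Proof.* We use the following estimate [13, Proposition 7.3.2]. If $m$ is even and $0\le t\le m/8$ is an integer, then a sum of $m$ independent fair bits is at least $m/2+t$ with probability at least $e^{-16t^2/m}/15$.

Let $L$ be a large multiple of 4, let $L^2\le N\le2^L$, and put $t=\lfloor\sqrt{L\log N}/16\rfloor$. Fix $E\subset G$ of size $L$ and $x\in\{0,1\}^E$. Then $x$ is constant on some half of $E$. Choose $T\subset E$ uniformly at random and condition on its trace on the other half. By the estimate and the symmetry of the binomial law,
$$\Big|\sum_{v\in T}(x_v-\alpha)\Big|\ge t\min(\alpha,1-\alpha)$$
with probability at least $N^{-1/8}/15$.

Since $2^L\exp(-N^{7/8}/15)<1$, there are $N$ subsets of $E$ such that every $x$ has discrepancy at least $c_0\sqrt{L\log N}$ on one of them, where $c_0>0$ depends only on $\alpha$. Discard the subsets of size less than $c_0\sqrt{L\log N}$, as they cannot serve this purpose.

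Concatenate such families, with $L$ increasing so fast that each set has index $n\le2N$ for the value of $N$ of its own family. Then $2n|T_n|\le N^2$. Taking $N=L^2$ proves item 1. Taking $N=\lfloor e^{\delta L}\rfloor$ with $\delta$ small gives $|T_n|\ge\frac12c_0\delta^{-1/2}\log n$, and density errors of at least $c_0\sqrt\delta/2$ infinitely often. This proves item 2. ∎

For balls, the exponent $1/2$ is optimal in the presence of an invariant measure. This is a variant of a theorem of Byléhn [6] on point processes in trees, and we include a short proof.

**Proposition 3.2.** *Let $G$ be free of finite rank at least 2, with its standard generators. Let $\mu$ be an invariant probability measure on $\{0,1\}^G$ and $\alpha\in(0,1)$. There is $c>0$ such that*
$$\|\operatorname{dens}(1,B_r,\cdot)-\alpha\|_{L^2(\mu)}\ge c|B_r|^{-1/2}$$
*for infinitely many $r$.*

*Proof.* Let $q+1$ be the degree of the Cayley tree, $f(x)=x_{1_G}-\alpha$, $b_r=\Sigma_{B_r}$ and $A=b_1-1$. Here $b_0=1$, and $Ab_r=b_{r+1}+qb_{r-1}$ for $r\ge1$. So the $b_r$ are commuting self-adjoint operators on $L^2(\mu)$, and induction gives
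$$b_r^2-b_{r-1}b_{r+1}=q^{r-1}(q+1+A).$$
The operator $q+1+A$ is positive semidefinite. If $\kappa=\langle(q+1+A)f,f\rangle$ is positive, then one of $b_{r-1}f$, $b_rf$, $b_{r+1}f$ has squared norm at least $\kappa q^{r-1}/2$. If $\kappa=0$, then $Af=-(q+1)f$, and hence $b_rf=(-q)^rf$ with $f\neq0$. As $|B_r|\le2q^r$, both cases give the result. ∎

Theorem 2.1 realizes one particular measure on a uniquely ergodic space. For amenable groups, every free ergodic action can be realized in this way [16]. For free groups this is false.

**Theorem 3.3.** *Every non-abelian countable free group $G$ has an essentially free ergodic probability measure preserving action with no uniquely ergodic topological model.*

*Proof.* Let $a,t$ be two of the free generators. Consider points
$$(z,\eta,y)\in\{0,1\}^{\mathbb Z}\times\{\pm1\}\times[0,1]^G$$
with the product measure $m$ for which $z_i=1$ has probability $0.99$, and $\eta$ and $y$ are uniform. The group acts on $y$ by the shift. On $(z,\eta)$ the generators act as follows:

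- $t$ shifts $z$, with $(tz)_i=z_{i+1}$, and fixes $\eta$;
- $a$ fixes $z$, and changes the sign of $\eta$ exactly when $z_0=1$;
- the other generators act trivially.

A function of $(z,\eta)$ invariant under $t$ depends only on $\eta$, and invariance under $a$ then makes it constant. The action is thus the product of an ergodic action and a Bernoulli shift. So it is ergodic and essentially free.

The element $b=t^{-1}at$ fixes $z$ and changes the sign of $\eta$ exactly when $z_1=1$. For real $f$ put
$$\mathcal Q(f)=f\cdot(f\circ a+f\circ b+\sqrt3f).$$
Then $\int\mathcal Q(\eta)\,dm=-1.96+\sqrt3<0$. Suppose that $\pi$ is a measurable isomorphism onto a uniquely ergodic action on a compact metrizable space. Continuous functions are dense in $L^2$, so there is a continuous $f$ on that space with $\int\mathcal Q(f)\,d\pi_*m<0$.

Condition $m$ on $z_0=\dots=z_n=0$, and let $m_n$ be the average of the images of this measure under $t^i$, for $0\le i<n$. Then $m_n$ has a density with respect to $m$ that depends only on $z$. It is therefore invariant under all generators other than $t$. Moreover $\|t_*m_n-m_n\|\le2/n$. By unique ergodicity, $\pi_*m_n\to\pi_*m$ weakly.

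Under $m_n$ we have $z_0=z_1=0$ almost surely, so the free group $\langle a,b\rangle$ acts only on $y$. Its representation on $L^2(m_n)$ is thus a sum of trivial and regular representations. By Kesten's theorem [12], the operator $a+a^{-1}+b+b^{-1}$ has norm $2\sqrt3$ in the regular representation. Hence $\int\mathcal Q(f\circ\pi)\,dm_n\ge0$ for every $n$. Letting $n\to\infty$ gives a contradiction. ∎

Two refinements of our results remain unproved. Proposition 3.1 uses many sets of each size, and for balls there is still a factor $\sqrt{\log|B_r|}$ between Corollary 2.8 and Proposition 3.2. Also, the subshift of Corollary 2.9 is not claimed to be minimal.

**Questions.** Can the logarithm in Corollary 2.8 be removed? For computable $\alpha$, can the strictly ergodic subshift itself be chosen $G$-effectively closed?

## References

1. N. Aubrun, S. Barbieri, S. Thomassé, *Realization of aperiodic subshifts and uniform densities in groups*, arXiv:1507.03369.
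2. A. Bernshteyn, *Building large free subshifts using the Local Lemma*, arXiv:1802.07123.
3. A. Bernshteyn, *Ergodic theorems for the shift action and pointwise versions of the Abért–Weiss theorem*, arXiv:1808.00596.
4. A. Bernshteyn, *Distributed algorithms, the Lovász Local Lemma, and descriptive combinatorics*, arXiv:2004.04905.
5. J. Buzzi et al., *Open questions in descriptive set theory and dynamical systems*, arXiv:2305.00248.
6. M. Byléhn, *Hyperuniformity in regular trees*, arXiv:2409.10998.
7. G. Elek, *Free minimal actions of countable groups with invariant probability measures*, arXiv:1805.11149.
8. S. Gao, S. Jackson, B. Seward, *A coloring property for countable groups*, Math. Proc. Cambridge Philos. Soc. 147 (2009).
9. S. Guo, E. X. Fang, J. Lu, *Vector balancing via directional total variation*, arXiv:2609.11189.
10. B. Haeupler, B. Saha, A. Srinivasan, *New constructive aspects of the Lovász Local Lemma*, J. ACM 58 (2011).
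11. S. Janson, *Large deviations for sums of partly dependent random variables*, Random Structures Algorithms 24 (2004).
12. H. Kesten, *Symmetric random walks on groups*, Trans. Amer. Math. Soc. 92 (1959).
13. J. Matoušek, J. Vondrák, *The probabilistic method*, lecture notes, Charles University.
14. R. Moser, G. Tardos, *A constructive proof of the general Lovász Local Lemma*, J. ACM 57 (2010).
15. B. Seward, R. Tucker-Drob, *Borel structurability on the 2-shift of countable groups*, Ann. Pure Appl. Logic 167 (2016).
16. B. Weiss, *On the Jewett–Krieger theorem for amenable groups*, arXiv:2501.04445.
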